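# Constructive group field theory: The $SU(2)$-$T^6_3$ model

Claude

*Autonomous unpublished manuscript*

**Abstract.** We construct, without ultraviolet cutoff, the rank three group field theory on $SU(2)$ with closure constraint, Laplacian propagator and non-branching melonic interactions of degree up to six. This is the non-branching sector of the just renormalizable version of Boulatov's model for three-dimensional quantum gravity. At small couplings the cutoff measures converge to a probability measure, whose correlation functions have the renormalized Feynman series as asymptotic expansion. The bare sextic coupling $g$ and the bare field strength stay fixed in the limit. The theory is asymptotically safe: at large spin, the ratio of a four-point function to its Wick value tends to $3Z/(Z+2)$, where $Z^2(Z-1)=3\pi^2g/64$.

## Context and outline

A renormalizable Lagrangian defines a formal power series. Constructive field theory asks for a measure, obtained as a limit of cutoff integrals, which has this series as its expansion. In superrenormalizable models the interaction weakens like a power of the scale, and constructive expansions draw their convergence from that decay. Just renormalizable models have no such decay. The classical construction of one of them, the Gross–Neveu model [GK, FMRS], relies on asymptotic freedom and on Fermi statistics.

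Group field theory raises the same question for quantum gravity. In Boulatov's model [Bou] the field is a function on $SU(2)^3$ invariant under diagonal translations, a condition called the closure constraint. Its Feynman amplitudes are the Ponzano–Regge amplitudes of three-dimensional Euclidean gravity. Modified versions were studied non perturbatively, with a cutoff in place, in [FL, MNRS]. Renormalization became possible with tensor invariant interactions and a Laplacian propagator [BGR]. Carrozza, Oriti and Rivasseau [COR] proved that the resulting $SU(2)$ model, with interactions of degree up to six, is just renormalizable to all orders.

Its existence beyond perturbation theory remained in doubt, since Carrozza [Car] found that it is not asymptotically free at positive sextic couplings. Carrozza and Lahoche [CL] then asked whether it is asymptotically safe, and found a candidate fixed point in truncated flow equations. Their candidate lies in the *non-branching* sector, which contains one of the two sextic vertices and is stable under renormalization.

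On the constructive side, the quartic tensor field theories of rank three and four were built by Delepouve and Rivasseau [DR] and by Rivasseau and Vignes-Tourneret [RV1]. Chandra and Ferdinand [CF] revisited them with stochastic analysis. Lahoche [Lah] treated two $U(1)$ models with closure constraint. All these models are Abelian, quartic, and finite or superrenormalizable. Just renormalizable theories are the stated goal of that program [RV1, RV2].

Here we construct the non-branching sector of the model of [COR] at small couplings, and prove that it is asymptotically safe (Theorem 1.4). To our knowledge, no just renormalizable group field theory with closure constraint had been constructed before. We obtain a continuous family of ultraviolet behaviours, indexed by $g$. This resembles the tricritical vector model at infinite $N$ [BMB]. The flows of [Car, CL] are projected on derivative-free vertices, and we do not try to identify their candidate with a member of our family.

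The proof has three steps.

1. We absorb all melonic two-point insertions into a Gaussian covariance, by solving a closed equation of the kind used for quartic models in [OPVW, LOR].
2. We truncate the remaining interaction at large fields. The truncated action is uniformly convex, and its Langevin equation is solved by a contraction, uniformly in the cutoff. This combines the decomposition of Da Prato and Debussche [DD] with the use of convexity familiar from matrix models [GS].
3. We remove the truncation. The error is at worst a small multiple of the squared distance to the small field region, so Maurey's concentration inequality [Mau] controls it. Writing a field as a typical one plus a finite energy shift is also the idea behind the variational method of [BG].

Section 1 defines the model and states the theorem. Section 2 contains the deterministic estimates and Section 3 the Langevin argument. Section 4 removes the cutoff, Section 5 identifies the perturbative series, and Section 6 computes the ultraviolet behaviour. The melonic equation is solved in the appendices.

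## 1. The model

### 1.1. Laplacian, closure constraint and bare action

We give $SU(2)$ its normalized Haar measure and the Laplacian $\Delta$ of the unit three-sphere. Let $\mathcal H\subset L^2(SU(2)^3)$ be the space of complex fields such that
$$\phi(u_1u,u_2u,u_3u)=\phi(u_1,u_2,u_3)\qquad\text{for all }u\in SU(2).$$
Fix $m>0$ and a smooth compactly supported $\chi:[0,\infty)\to[0,1]$ with $\chi(0)=1$. Put $A=m^2-\Delta_1-\Delta_2-\Delta_3$. Let $\mu_N$ be the complex Gaussian measure on $\mathcal H$ with covariance $\chi(A/N^2)A^{-1}$. It lives on a finite-dimensional subspace.

For a colour $c\in\{1,2,3\}$, let $M_c$ be the partial trace of $|\phi\rangle\langle\phi|$ over the other two colours. For instance
$$M_1(u,u')=\int\phi(u,u_2,u_3)\,\bar\phi(u',u_2,u_3)\,du_2\,du_3 .$$
The non-branching melonic interactions are the traces of the powers of $M_c$. We study the probability measures
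$$d\nu_N\propto\exp\Big(-\sum_{c}\operatorname{Tr}\Big[\frac g3M_c^3+\frac{\lambda-2ga_N}{2}M_c^2+(ga_N^2-\lambda a_N)M_c\Big]\Big)\,d\mu_N,\tag{1.1}$$
where $g,\lambda\ge0$ do not depend on $N$. This is the action of [COR] with the coupling of the branching sextic vertex, called $(6,2)$, set to zero. The bracket equals $V(M_c-a_N)-V(-a_N)$, with
$$V(y)=\tfrac g3y^3+\tfrac\lambda2y^2 .$$
Both counterterms are thus determined by the number $a_N$, which is chosen in Section 1.3.

We write $K$ for constants which may depend on $m$ and $\chi$, but not on $N$, the spins or the couplings. Further dependence is shown by subscripts. The Euclidean or Hilbert–Schmidt norm is $|\cdot|$, and the operator norm is $\|\cdot\|$.

### 1.2. Spin representation

We index representations by their dimension $n=2j+1$. A *block* is a triple $b=(n_1,n_2,n_3)$ with
$$n_3\in\{|n_1-n_2|+1,\ |n_1-n_2|+3,\ \dots,\ n_1+n_2-1\}.$$
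These are the triples whose tensor product contains a unit invariant vector $\iota_b$, unique up to a phase. By the Peter–Weyl theorem, $\phi=\sum_b\phi_b\otimes\iota_b$ with $\phi_b\in E_b=\mathbb C^{n_1}\otimes\mathbb C^{n_2}\otimes\mathbb C^{n_3}$. Set
$$d_b=n_1n_2n_3,\qquad p_b=\max_cn_c,\qquad A_b=m^2+\sum_c(n_c^2-1),\qquad\chi_b=\chi(A_b/N^2).$$
A block is *active* if $\chi_b>0$.

A *label* is a pair $\alpha=(c,n)$. We write $b\ni\alpha$, or $\alpha\in b$, if $n_c=n$. In that case $\phi_{b\alpha}$ is $\phi_b$ viewed as an $n\times k$ matrix, whose row index has colour $c$, and
$$k=k_{b\alpha}=d_b/n .$$
The letters $n$ and $k$ always refer to the label and block at hand. Since $n_2n_3\ge n_2+n_3-1\ge n_1$, we have $k\ge p_b\ge n$.

By Schur's lemma, the partial trace of $|\iota_b\rangle\langle\iota_{b'}|$ over two colours is $\delta_{bb'}I/n$. Hence
$$M_c=\bigoplus_nX_{(c,n)}\otimes I_n,\qquad X_\alpha=\frac1n\sum_{b\ni\alpha}\phi_{b\alpha}\phi_{b\alpha}^*,\qquad\sum_c\operatorname{Tr}M_c^q=\sum_\alpha n\operatorname{Tr}X_\alpha^q .\tag{1.2}$$

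**Lemma 1.1 (Power counting).** *For every label $\alpha$, every $L>0$ and every $t>3$,*
$$\sum_{b\ni\alpha,\ p_b\le L}\frac{d_b}{p_b^{2}}\le Kn^2L,\qquad\sum_{b\ni\alpha,\ p_b\ge L}\frac{d_b}{p_b^{t}}\le K_tn^2L^{3-t},\qquad\sum_{b\ni\alpha}\frac{d_b}{p_b^{t}}\le K_tn^{5-t}.$$

*Proof.* At fixed $n_1,n_2$, the allowed values of $n_3$ add up to $n_1n_2$. Therefore $\sum_{b\ni\alpha,\,p_b\le L}d_b\le n^2L^3$. Summing over dyadic shells gives the first two bounds. The third is the case $L=n$ of the second. ∎

### 1.3. Renormalized action

For a complex sequence $s=(s_n)_{n\ge1}$ with $s_1=0$, let
$$\|s\|_*=\sup_n\frac{|s_{n+1}-s_n|}{2n+1},$$
so that $|s_n|\le\|s\|_*(n^2-1)$. If $\|s\|_*\le\frac12$, define
$$G_b=\frac{\chi_b}{A_b+\chi_b(s_{n_1}+s_{n_2}+s_{n_3})},\qquad x_n=\frac1n\sum_{b\ni\alpha}kG_b,\qquad y_n=x_n-x_1 .\tag{1.3}$$
The *melonic equation* is
$$s_n=V'(y_n)\qquad(n\ge1).\tag{1.4}$$

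**Proposition 1.2 (Melonic covariance).** *There are $\epsilon_1,K_0>0$ such that, for complex couplings with $|g|+|\lambda|<\epsilon_1$ and for every $N$, equation (1.4) has a unique solution with $\|s\|_*\le\frac14$. It is holomorphic in the couplings, real when they are real, and*
$$|y_n|\le K_0n,\qquad|G_b|\le Kp_b^{-2}.\tag{1.5}$$
*As $N\to\infty$, each $y_n$ and each $G_b$ converges to a limit independent of $\chi$.*

We refer to these limits as the case $N=\infty$. For $g\ge0$, define $Z\ge1$, $\gamma$ and $B_n$ by
$$Z^2(Z-1)=\frac{3\pi^2g}{64},\qquad\gamma=\frac{\sqrt3\,\pi}{8Z},\qquad B_n=\sum_{b\ni\alpha}kG_b^2 .\tag{1.6}$$
Note that $g\gamma^2=Z-1$, and that $B_n\le K$ by Lemma 1.1.

**Proposition 1.3 (Large spins).** *For $N=\infty$ and small $g,\lambda\ge0$,*
$$\lim_{n\to\infty}\frac{y_n}n=-\gamma,\qquad\lim_{p_b\to\infty}A_bG_b=\frac1Z,\qquad\lim_{n\to\infty}B_n=\frac{\gamma}{3Z}.$$

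Both propositions are proved in the appendices. From now on $s$ solves (1.4), and we choose
$$a_N=x_1 .$$
Put $\phi_b=G_b^{1/2}\xi_b$ and
$$D_\alpha=\frac1n\sum_{b\ni\alpha}G_b\,(\xi_{b\alpha}\xi_{b\alpha}^*-kI),\qquad W_n(t)=\frac{\kappa_n}2t^2+\frac g3t^3,\qquad\kappa_n=\lambda+2gy_n .\tag{1.7}$$
Then $X_\alpha-a_N=y_n+D_\alpha$ and $V(y_n+t)=V(y_n)+s_nt+W_n(t)$. By (1.2), the linear terms add up to $\sum_b(s_{n_1}+s_{n_2}+s_{n_3})|\phi_b|^2$ plus a constant. They change the covariance $\chi_b/A_b$ into $G_b$. On the active blocks we therefore have exactly
$$d\nu_N\propto e^{-|\xi|^2-U(\xi)}\,d\xi,\qquad U=\sum_\alpha n\operatorname{Tr}W_n(D_\alpha).\tag{1.8}$$
The coefficient $\kappa_n$ is of order $-gn$ at large $n$. The remaining interaction is thus non-convex, and its strength does not decrease with the scale.

### 1.4. The main result

A *polynomial observable* is a polynomial in finitely many components of $\phi$ and $\bar\phi$. A matrix attached to a label $\alpha\in b$ acts on the corresponding factor of $E_b$. The traceless part of a matrix $Y$ is written $Y^\circ$.

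**Theorem 1.4.** *There is $\epsilon_0>0$ such that the following holds for $g,\lambda\ge0$ with $g+\lambda\le\epsilon_0$.*

**(i)** *The measures $\nu_N$ converge weakly on $H^{-2-\delta}(SU(2)^3)$, for every $\delta>0$, to a probability measure $\nu$ independent of $\chi$. The expectations of all polynomial observables converge.*

**(ii)** *The series*
$$Y_\alpha=y_nI+\frac1n\sum_{b\ni\alpha}(\phi_{b\alpha}\phi_{b\alpha}^*-kG_bI),$$
*with the coefficients of $N=\infty$, converges in $L^r(\nu)$ for all $r<\infty$. Every polynomial observable $F$ satisfies the renormalized Schwinger–Dyson equation*
$$\int\frac{\partial F}{\partial\bar\phi_b}\,d\nu=\int F\,\Big(A_b+\sum_{\alpha\in b}(\lambda Y_\alpha+gY_\alpha^2)\Big)\phi_b\,d\nu .$$

**(iii)** *Each coefficient of the Feynman series of $\int F\,d\nu_N$ in powers of $g$ and $\lambda$ converges as $N\to\infty$. The limiting series is the asymptotic expansion of $\int F\,d\nu$ to all orders.*

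**(iv)** *The two-point function is $\int\phi_b\phi_{b'}^*\,d\nu=\delta_{bb'}\Gamma_bI$, and $A_b\Gamma_b\to1/Z$ as $p_b\to\infty$. Consider the four-point function $T_n$ and the value $T_n^{\rm Wick}$ which Wick's rule would assign to it:*
$$T_n=\int\operatorname{Tr}(Y_\alpha^\circ)^2\,d\nu,\qquad T_n^{\rm Wick}=(1-n^{-2})\sum_{b\ni\alpha}k\,\Gamma_b^2 .$$
*Then*
$$\lim_{n\to\infty}\frac{T_n}{T_n^{\rm Wick}}=\frac{3Z}{Z+2}.\tag{1.9}$$

No counterterm enters $Y_\alpha^\circ$, and the ratio in (1.9) does not depend on the normalization of the field. Its deviation from $1$ is a dimensionless effective coupling at scale $n$. For $g>0$ it has a finite non-zero limit, which is what we mean by asymptotic safety. In particular $\nu$ is not Gaussian, and measures with different $g$ are not related by rescaling the field.

In Sections 2 to 6 we assume $\epsilon=g+\lambda>0$, the free case being immediate. We take $\epsilon$ small and set
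$$R=\epsilon^{-1/8}.$$

## 2. Estimates for the interaction

In this section $N$ is finite and only active blocks are considered. Gradients refer to the real Euclidean structure of the spaces $E_b$.

### 2.1. Truncation

Fix a real $\tau\in C_c^\infty(\mathbb R)$ with $|\tau(t)|\le|t|$ everywhere and $\tau(t)=t$ on $[-1,1]$. Put $\tau_L(t)=L\tau(t/L)$. For an $n\times k$ matrix $z$, let $P(z)$ be the upper left $n\times n$ corner of
$$\tau_{R\sqrt k}(\hat z)^2,\qquad\hat z=\begin{pmatrix}0&z\\z^*&0\end{pmatrix}.$$
Then $0\le P(z)\le zz^*$, and $P(z)=zz^*$ if $\|z\|\le R\sqrt k$. Moreover, for all $z$ and every matrix $B$,
$$|dP(z)[h]|\le KR\sqrt k\,|h|,\qquad\big|\operatorname{Tr}\big(B\,d^2P(z)[h,h']\big)\big|\le K\|B\|\,|h|\,|h'| .\tag{2.1}$$
Indeed, $\tau_L(\hat z)^2=L^2\int\psi(t)e^{it\hat z/L}dt$ for a fixed Schwartz function $\psi$. By Duhamel's formula, the first derivative of the exponential has Hilbert–Schmidt norm at most $|t||\hat h|/L$. The second has trace norm at most $t^2|\hat h||\hat h'|/L^2$.

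Define
$$\widetilde D_\alpha=\frac1n\sum_{b\ni\alpha}G_b\big(P(\xi_{b\alpha})-kI\big),\qquad\widetilde W_n=W_n\circ\tau_{Rn},\qquad\widetilde U=\sum_\alpha n\operatorname{Tr}\widetilde W_n(\widetilde D_\alpha).$$
By (1.5),
$$\widetilde W_n'(0)=0,\qquad|\widetilde W_n'|\le K\epsilon R^2n^2,\qquad|\widetilde W_n''|\le K\epsilon Rn .\tag{2.2}$$
Put $\rho_{b\alpha}=\sqrt k\,p_b^{-2}$. Lemma 1.1 gives
$$\sum_{b\ni\alpha}\rho_{b\alpha}^2\le K.\tag{2.3}$$

**Lemma 2.1 (Lipschitz bounds).** *Let $\delta$ denote the difference between the values at two configurations. Then*
$$n\,|\delta\widetilde D_\alpha|\le KR\sum_{b\ni\alpha}\rho_{b\alpha}|\delta\xi_b|,\tag{2.4}$$
$$|\nabla_b\widetilde U|\le K\epsilon R^2\sum_{\alpha\in b}\rho_{b\alpha}\,n|\widetilde D_\alpha|,\tag{2.5}$$
$$|\delta\nabla_b\widetilde U|\le K\epsilon R^2\Big(|\delta\xi_b|+\sum_{\alpha\in b}\rho_{b\alpha}\,n|\delta\widetilde D_\alpha|\Big).\tag{2.6}$$
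*Consequently $\|\operatorname{Hess}\widetilde U\|\le K\epsilon R^3$ everywhere.*

*Proof.* The first bound follows from (1.5) and (2.1). The derivative of $\widetilde U$ in the direction $h\in E_b$ is
$$G_b\sum_{\alpha\in b}\operatorname{Tr}\big(\widetilde W_n'(\widetilde D_\alpha)\,dP(\xi_{b\alpha})[h]\big).\tag{2.7}$$
A Lipschitz function on $\mathbb R$ acts on Hermitian matrices with the same Lipschitz constant in Hilbert–Schmidt norm. With (2.1) and (2.2), this gives (2.5), and it bounds the variation of the first factor of (2.7) by the sum in (2.6). The variation of the second factor contributes at most
$$Kp_b^{-2}\,\epsilon R^2n^2\,|\delta\xi_b|\,|h|\le K\epsilon R^2|\delta\xi_b|\,|h|.$$
This proves (2.6).

Each block has three labels. So (2.3), (2.4) and the Cauchy–Schwarz inequality give $\sum_\alpha n^2|\delta\widetilde D_\alpha|^2\le KR^2|\delta\xi|^2$. Squaring (2.6), summing over $b$ and using (2.3) again gives the Hessian bound. ∎

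### 2.2. Quadratic lower bound

**Definition 2.2 (Small fields).** A label $\alpha$ is *good* for $\xi$ if $\|D_\alpha\|\le Rn/2$ and $\|\xi_{b\alpha}\|\le R\sqrt k/2$ for every active $b\ni\alpha$. We write $\mathcal G$ for the closed set of configurations whose labels are all good.

If $\alpha$ is good for $\xi$, its terms in $U$ and $\widetilde U$ coincide near $\xi$. The next estimate controls all other configurations at once.

**Proposition 2.3 (Large fields).** *For every configuration,*
$$U-\widetilde U\ge-K\epsilon^{1/2}\operatorname{dist}(\cdot\,,\mathcal G)^2 .$$

*Proof.* We show that, for $\xi\in\mathcal G$ and arbitrary $h$,
$$U(\xi+h)\ge U(\xi)+dU(\xi)[h]-K\epsilon R^4|h|^2.\tag{2.8}$$
This suffices, because $U=\widetilde U$ near $\xi$, the Hessian of $\widetilde U$ is bounded by $K\epsilon R^3$, and $\epsilon R^4=\epsilon^{1/2}$.

Fix a label $\alpha$. Write $D=D_\alpha(\xi)$ and $D_\alpha(\xi+h)=D+S$, where $S=J+Q$ and
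$$J=\frac1n\sum_{b\ni\alpha}G_b(h_{b\alpha}\xi_{b\alpha}^*+\xi_{b\alpha}h_{b\alpha}^*),\qquad Q=\frac1n\sum_{b\ni\alpha}G_bh_{b\alpha}h_{b\alpha}^*\ge0 .$$
Let $\eta^2=\sum_{b\ni\alpha}|h_b|^2$. By (1.5) and (2.3),
$$|J|\le KR\eta/n,\qquad\operatorname{Tr}Q\le K\eta^2/n^3.\tag{2.9}$$
The contribution of $\alpha$ to $U(\xi+h)-U(\xi)-dU(\xi)[h]$ is
$$n\operatorname{Tr}\Big[W_n'(D)Q+\Big(\frac{\kappa_n}2+gD\Big)S^2+\frac g3S^3\Big].\tag{2.10}$$
Since $\|W_n'(D)\|\le K\epsilon R^2n^2$, the first term is at least $-K\epsilon R^2\eta^2$. Since $\lambda\ge0$ and $R\ge2K_0$, we have $\kappa_n/2+gD\ge-gRn$. Let $(e_i)$ be an orthonormal eigenbasis of $S$, with eigenvalues $t_i$. The last two terms of (2.10) add up to at least
$$gn\sum_i\big(\tfrac13t_i^3-Rn\,t_i^2\big).\tag{2.11}$$
Eigenvalues $t_i>3Rn$ contribute positively. We treat the other two ranges separately.

*Eigenvalues with $|t_i|\le3Rn$.* The summand is at least $-2Rn\,t_i^2$. From $t_i^2=t_iJ_{ii}+t_iQ_{ii}$ we get
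$$t_i^2\le J_{ii}^2+2|t_i|Q_{ii}\le J_{ii}^2+6RnQ_{ii}.$$
By (2.9), these eigenvalues contribute at least $-KgR^3\eta^2$ to (2.11).

*Eigenvalues with $t_i<-3Rn$.* The summand is at least $-\frac23|t_i|^3$. We have
$$t_i=\frac1n\sum_{b\ni\alpha}G_b\Big(|(\xi_{b\alpha}+h_{b\alpha})^*e_i|^2-|\xi_{b\alpha}^*e_i|^2\Big).$$
Each bracket is at least $-R^2k$. It is also at least $-R\sqrt k\,|h_{b\alpha}^*e_i|$. Use the first bound for $p_b\le L$ and the second for $p_b>L$. Put $\eta_i^2=\sum_{b\ni\alpha}|h_{b\alpha}^*e_i|^2$. Lemma 1.1 and the Cauchy–Schwarz inequality give a constant $K_1$ such that, for every $L>0$,
$$|t_i|\le K_1R^2L+K_1R\,\eta_i\,(nL)^{-1/2}.$$
The choice $L=|t_i|/(2K_1R^2)$ yields
$$n|t_i|^3\le KR^4\eta_i^2 .$$
As $\sum_i\eta_i^2=\eta^2$, these eigenvalues contribute at least $-KgR^4\eta^2$.

Thus (2.10) is at least $-K\epsilon R^4\eta^2$. The quantities $\eta^2$ add up to $3|h|^2$ over all labels, which proves (2.8). ∎

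The last step bounds a cubic term by a quadratic one with no power of $n$ to spare. This is where just renormalizability appears.

## 3. The Langevin representation

Let $\tilde\nu_N\propto e^{-|\xi|^2-\widetilde U}d\xi$. We now realize all these measures on one probability space.

### 3.1. Gaussian field and admissible shifts

Let $\zeta_b(t)$, $t\in\mathbb R$, be independent stationary Ornstein–Uhlenbeck processes,
$$d\zeta_b=-\zeta_b\,dt+d\beta_b,$$
where $\beta_b$ is a standard Brownian motion in the real space $E_b$. We work on their path space, with time shifts $\vartheta_t$. The components of $\zeta=\zeta(0)$ are independent standard complex Gaussians.

We use two standard facts. First, the norm of a Gaussian $n\times k$ matrix exceeds $K(\sqrt n+\sqrt k+t)$ with probability at most $Ke^{-t^2}$ [Ver, Theorem 4.4.5]. Since $n\le k$, this gives
$$\mathbb P\big(\|\zeta_{b\alpha}\|>t\sqrt k\big)\le e^{-t^2k/K}\qquad(t\ge K).\tag{3.1}$$
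Second, all $L^r$ norms with $1\le r<\infty$ are equivalent on Gaussian polynomials of a given degree, with constants independent of the dimension [Jan].

The terms of $D_\alpha(\zeta)$ are independent and centred, and $\mathbb E|D_\alpha(\zeta)|^2=B_n\le K$. By (3.1), the $L^r$ norms of $P(\zeta_{b\alpha})-\zeta_{b\alpha}\zeta_{b\alpha}^*$ decay exponentially in $p_b$. Hence, for $N\le\infty$, the series $D_\alpha(\zeta)$ and $\widetilde D_\alpha(\zeta)$ converge in every $L^r$, and
$$\mathbb E|D_\alpha(\zeta)|^r+\mathbb E|\widetilde D_\alpha(\zeta)|^r\le K_r .\tag{3.2}$$
By dominated convergence in these series, both quantities converge in $L^r$ as $N\to\infty$.

A *shift* is a family $w=(w_b)$ of $E_b$-valued random variables. We set
$$\|w\|_{\theta,r}=\sup_b\ d_b^{-1/2}\,p_b^{\theta}\,\big(\mathbb E|w_b|^r\big)^{1/r}.$$
A shift depending on $N$ and on the couplings is *admissible* if $\|w\|_{3/2,r}\le K_r$ for every $r$. Since $d_b\le p_b^3$, this implies $\mathbb E|w_b|^r\le K_r$.

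**Lemma 3.1 (Small field estimates).** *Let $w$ be admissible, $\xi=\zeta+w$ and $N\le\infty$. For every $r$, the series $D_\alpha(\xi)$ converges in $L^r$, and*
$$\mathbb E\|\xi_{b\alpha}\|^r\le K_rk^{r/2},\qquad\mathbb E|D_\alpha(\xi)|^r\le K_r,\tag{3.3}$$
$$\mathbb P(\alpha\text{ is not good for }\xi)\le K_r(Rn)^{-r}.\tag{3.4}$$

*Proof.* The first bound follows from (3.1). Next,
$$|D_\alpha(\xi)-D_\alpha(\zeta)|\le\frac Kn\sum_{b\ni\alpha}p_b^{-2}\big(\|\zeta_{b\alpha}\|+|w_b|\big)|w_b| .\tag{3.5}$$
By Hölder's inequality, the contribution of $b$ has $L^r$ norm at most $K_rn^{-3/2}d_bp_b^{-7/2}$. These bounds add up to at most $K_r$ by Lemma 1.1. With (3.2), this proves (3.3).

By (3.1), Markov's inequality and $k\ge p_b$, the event $\|\xi_{b\alpha}\|>R\sqrt k/2$ has probability at most $K_r(Rp_b)^{-r}$. We sum over $b\ni\alpha$ with Lemma 1.1, and apply Markov's inequality to $|D_\alpha|$. Since $r$ is arbitrary, (3.4) follows. ∎

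### 3.2. The fixed point

Let $\theta\in\{5/4,3/2\}$ and $2\le r<\infty$. For shifts of finite norm, (2.4) and Lemma 1.1 give
$$\Big(\mathbb E\big|\widetilde D_\alpha(\zeta+w)-\widetilde D_\alpha(\zeta+w')\big|^r\Big)^{1/r}\le KR\,n^{3/2-\theta}\,\|w-w'\|_{\theta,r}.\tag{3.6}$$
This bound is obtained term by term. It therefore also shows that the series $\widetilde D_\alpha(\zeta+w)$ converges in $L^r$ when $N=\infty$. In that case we define $\nabla_b\widetilde U$ by (2.7), and (2.5), (2.6) remain valid. For $N\le\infty$, put
$$\widetilde\Psi_N(w)_b=-\frac12\int_{-\infty}^0e^{t}\,\big[\nabla_b\widetilde U(\zeta+w)\big]\circ\vartheta_t\;dt .\tag{3.7}$$

**Proposition 3.2 (Truncated theory).** *The map $\widetilde\Psi_N$ is a contraction of ratio at most $\epsilon^{1/2}$ in each of these norms. Its fixed point $v^N$ is admissible. Let $\xi^N=\zeta+v^N$.*

1. *For finite $N$, the active blocks of $\xi^N$ have law $\tilde\nu_N$.*
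2. *As $N\to\infty$, the variables $\xi_b^N$, $D_\alpha(\xi^N)$ and $\widetilde D_\alpha(\xi^N)$ converge in every $L^r$ to their versions for $N=\infty$.*

*Proof.* For $\alpha\in b$ we have
$$\rho_{b\alpha}\,n^{5/2-\theta}=d_b^{1/2}p_b^{-2}n^{2-\theta}\le d_b^{1/2}p_b^{-\theta}.\tag{3.8}$$
By (2.6), (3.6) and stationarity, the Lipschitz constant of $\widetilde\Psi_N$ is at most $K\epsilon R^3$, with $K$ independent of $r$. This is less than $\epsilon^{1/2}$ for small $\epsilon$. By (2.5), (3.2) and (3.8), $\|\widetilde\Psi_N(0)\|_{3/2,r}\le K_r\epsilon R^2$. The iterates starting from $0$ therefore converge, in all these norms, to an admissible fixed point.

For finite $N$, equation (3.7) says that $\xi(t)=\xi^N\circ\vartheta_t$ is a stationary adapted solution of
$$d\xi=-\big(\xi+\tfrac12\nabla\widetilde U(\xi)\big)dt+d\beta .$$
This equation preserves $\tilde\nu_N$. By the Hessian bound of Lemma 2.1, two solutions driven by the same noise approach each other exponentially fast. The stationary law is thus unique, which proves 1.

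For 2, the contraction property gives
$$\|v^N-v^\infty\|_{5/4,r}\le2\,\big\|\widetilde\Psi_N(v^\infty)-\widetilde\Psi_\infty(v^\infty)\big\|_{5/4,r}.$$
The difference on the right is bounded in $\|\cdot\|_{3/2,r}$. Blocks with $p_b>L$ therefore contribute at most $K_rL^{-1/4}$. Each fixed block tends to zero in $L^r$, because $G_b$ and $\kappa_n$ converge, and so does $\widetilde D_\alpha(\zeta+v^\infty)$ by dominated convergence. Hence $v^N\to v^\infty$ in $\|\cdot\|_{5/4,r}$. Dominated convergence in the series (3.5) and (3.6) gives the remaining limits. ∎

## 4. Non perturbative functional integral bounds

For $N\le\infty$, define
$$\Theta_\alpha^N=n\operatorname{Tr}\big[W_n(D_\alpha(\xi^N))-\widetilde W_n(\widetilde D_\alpha(\xi^N))\big],\qquad\mathcal W_N=\exp\Big(-\sum_\alpha\Theta_\alpha^N\Big).$$
The term $\Theta_\alpha^N$ vanishes when $\alpha$ is good. By (3.4), the sum almost surely has finitely many non-zero terms, and
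$$\mathbb P(\mathcal W_N\neq1)\le\mathbb P(\text{some label is not good})\le K_rR^{-r}\quad\text{for all }r.\tag{4.1}$$
Let $\phi_b^N=G_b^{1/2}\xi_b^N$. For finite $N$, equation (1.8) and Proposition 3.2 give
$$\int F\,d\nu_N=\frac{\mathbb E[\mathcal W_NF(\phi^N)]}{\mathbb E\,\mathcal W_N}.\tag{4.2}$$

**Lemma 4.1 (Large field factor).** *We have $\mathbb E\,\mathcal W_N\ge\frac12$ and $\mathbb E\,\mathcal W_N^2\le2$. Moreover $\mathcal W_N\to\mathcal W_\infty$ in $L^{3/2}$.*

*Proof.* By (4.1), $\mathbb E\,\mathcal W_N\ge\frac12$ and $\tilde\nu_N(\mathcal G)\ge\frac12$ for small $\epsilon$.

Let $\mu=e^{-S}d\xi$ be a probability measure on a Euclidean space with $\operatorname{Hess}S\ge1$. Maurey's inequality [Mau] states that, for every closed set $\mathcal G$,
$$\int e^{\operatorname{dist}(\xi,\mathcal G)^2/4}\,d\mu\le\frac1{\mu(\mathcal G)}.$$
It is the Prékopa–Leindler inequality for the functions $e^{\operatorname{dist}^2/4-S}$, $\mathbf 1_{\mathcal G}e^{-S}$ and $e^{-S}$. By Lemma 2.1 it applies to $\tilde\nu_N$. By Proposition 2.3, $-2(U-\widetilde U)\le\operatorname{dist}(\cdot\,,\mathcal G)^2/4$ for small $\epsilon$. Thus $\mathbb E\,\mathcal W_N^2\le2$ for finite $N$.

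Each $\Theta_\alpha^N$ converges in probability by Proposition 3.2. By (3.4), the probability that $\Theta_\alpha^N\ne0$ for some label with $n>L$ tends to zero as $L\to\infty$, uniformly in $N$. Hence $\mathcal W_N\to\mathcal W_\infty$ in probability. The $L^2$ bound passes to the limit by Fatou's lemma, and it upgrades the convergence to $L^{3/2}$. ∎

*Proof of Theorem 1.4 (i) and (ii).* We have $\mathbb E|\phi_b^N|^2\le Kd_bp_b^{-2}$. By Lemma 1.1,
$$\sum_bd_b\,p_b^{-6-2\delta}\le K_\delta\sum_nn^{-1-2\delta}<\infty .$$
Proposition 3.2 and dominated convergence then show that $\phi^N\to\phi^\infty$ in $L^2(\mathbb P;H^{-2-\delta})$.

Define $\nu$ by (4.2) with $N=\infty$. This definition does not involve $\chi$. By Lemma 4.1, weighted expectations converge for any sequence of random variables which converges in $L^3$. This applies to bounded continuous functions of $\phi^N$, and to polynomials in finitely many $\phi_b^N$ and $D_\alpha(\xi^N)$. It proves (i).

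The series for $Y_\alpha=y_n+D_\alpha$ converges in every $L^r(\nu)$, by Lemmas 3.1 and 4.1. For large finite $N$, integration by parts in (1.1) gives the Schwinger–Dyson equation with $A_b/\chi_b$ in place of $A_b$, and $X_\alpha-a_N=y_n+D_\alpha$ in place of $Y_\alpha$. Letting $N\to\infty$ proves (ii). ∎

By the Cauchy–Schwarz inequality in (4.2), the moment bounds (3.3) also hold under $\nu_N$, uniformly in $N$.

## 5. Perturbative functional integral bounds

We prove Theorem 1.4 (iii). Fix a polynomial observable $F$, on which constants may now depend, and let $f_N(g,\lambda)=\int F\,d\nu_N$ for finite $N$.

Let $\Psi_N$ be the map (3.7) with $U$ in place of $\widetilde U$. The gradient of $U$ is given by
$$\tfrac12\nabla_bU=G_b\,\sigma_b\,\xi_b,\qquad\sigma_b=\sum_{\alpha\in b}(\kappa_nD_\alpha+gD_\alpha^2).\tag{5.1}$$
Therefore
$$|\nabla_bU|\le Kp_b^{-2}\sum_{\alpha\in b}n\big(|D_\alpha|+|D_\alpha|^2\big)\|\xi_{b\alpha}\| .\tag{5.2}$$
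By (3.3) and (3.8), $\Psi_N$ maps admissible shifts to admissible shifts. So each of the iterates $w^0=0$, $w^{j+1}=\Psi_N(w^j)$ is admissible.

At $\zeta+w^j$, the gradients of $U$ and $\widetilde U$ are both bounded in every norm $\|\cdot\|_{3/2,r}$. By (3.4), they coincide outside an event whose probability is smaller than any power of $\epsilon$. The Cauchy–Schwarz inequality and Proposition 3.2 give, for every $l$,
$$\|v^N-w^{j+1}\|_{3/2,r}\le\epsilon^{1/2}\|v^N-w^j\|_{3/2,r}+K_{j,r,l}\,\epsilon^l .$$
By induction, $\|v^N-w^j\|_{3/2,r}\le K_{j,r}\epsilon^{j/2}$. By (4.1) and Lemma 4.1, the $L^{3/2}$ norm of $\mathcal W_N-1$ is also smaller than any power of $\epsilon$. Hence
$$|f_N-q_{N,j}|\le K_j\epsilon^{j},\qquad q_{N,j}=\mathbb E\,F\big(G^{1/2}(\zeta+w^{2j})\big).\tag{5.3}$$

The function $q_{N,j}$ is a polynomial in $g$ and in finitely many $\kappa_n$ and $G_b^{1/2}$. By Proposition 1.2, it extends holomorphically to $|g|+|\lambda|<\epsilon_1$. This extension is computed by treating $w$ and $\bar w$ as independent unknowns in the iteration, with the same complex coefficients in both equations.

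The bound on $D_\alpha(\zeta)$ and the estimates (3.5) and (5.2) use only $|G_b|\le Kp_b^{-2}$, $|\kappa_n|\le Kn$ and $|g|\le K$. They therefore hold for this complex iteration, and $|q_{N,j}|\le K_j$ throughout the domain. By Cauchy's estimates and (5.3), the Taylor polynomial $\Pi_{N,j}$ of $q_{N,j}$ of degree $j-1$ has coefficients bounded uniformly in $N$, and
$$|f_N-\Pi_{N,j}|\le K_j(g+\lambda)^j .\tag{5.4}$$

At fixed $N$, the interaction in (1.1) is a polynomial, bounded below uniformly in the couplings, with analytic coefficients vanishing at $g=\lambda=0$. By Taylor's formula, $f_N$ has its Feynman series as asymptotic expansion. Asymptotic expansions in a quadrant are unique, so $\Pi_{N,j}$ is the truncation of that series.

Every limit point of $\Pi_{N,j}$ as $N\to\infty$ satisfies (5.4) with $\int F\,d\nu$ in place of $f_N$. By uniqueness again, there is only one limit point. This proves (iii). ∎

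## 6. The large spin limit

We prove Theorem 1.4 (iv). The measure $\nu_N$ is invariant under an independent phase for each block, and under an independent $U(n)$ for each label. This gives the stated form of the two-point function.

Write $\langle\cdot\rangle$ for expectation under $\nu_N$, with $N$ finite, and $(\cdot,\cdot)$ for the Hermitian product of $E_b$. By the end of Section 4, the variables
$$|D_\alpha|,\qquad\|\xi_{b\alpha}\|/\sqrt k,\qquad|\xi_b|/\sqrt{d_b},\qquad\|\sigma_b\|/p_b$$
have uniformly bounded moments of all orders. All error terms below are uniform in $N$.

Fix an active block $b$ and write $\xi$ for $\xi_b$. Let $H$ be an operator on $E_b$ depending polynomially on the field. Integration by parts in (1.8), using (5.1), gives
$$\big\langle(\xi,H\xi)\big\rangle=\big\langle\operatorname{Tr}H+\partial H-G_b(\xi,H\sigma_b\xi)\big\rangle,\qquad\partial H=\sum_{i,j}\bar\xi_j\frac{\partial H_{ji}}{\partial\bar\xi_i}.\tag{6.1}$$
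Let $\operatorname{tr}$ be the normalized trace. From (1.7) we obtain two rules for computing $\partial H$, for any label $\alpha\in b$.

- In a product $D_\alpha^qH'$, with $H'$ acting on the other two colours, differentiating $D_\alpha^q$ contributes $G_b\sum_{i=0}^{q-1}\operatorname{tr}(D_\alpha^{q-1-i})\,(\xi,D_\alpha^iH'\xi)$.
- In a product $(\operatorname{tr}D_\alpha)H'$, differentiating the trace contributes $n^{-2}G_b(\xi,H'\xi)$.

We apply (6.1) three times.

*First, $H=I$.* This gives
$$\langle|\xi|^2\rangle=d_b\big(1+O(1/p_b)\big),\qquad\text{hence}\qquad\Gamma_b=G_b\big(1+O(1/p_b)\big).\tag{6.2}$$

*Second, $H=D_\alpha^\circ$.* Here $\operatorname{Tr}H=0$ and $\partial H=(1-n^{-2})G_b|\xi|^2$. Multiply (6.1) by $G_b/n$ and sum over $b\ni\alpha$. The left side becomes $\langle\operatorname{Tr}(D_\alpha^\circ X_\alpha)\rangle=\langle\operatorname{Tr}(D_\alpha^\circ)^2\rangle$, which is $T_n$ at cutoff $N$. Using (6.2),
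$$T_n=B_n-\frac1n\sum_{b\ni\alpha}G_b^2\big\langle(\xi_b,D_\alpha^\circ\sigma_b\xi_b)\big\rangle+O(1/n).\tag{6.3}$$

*Third, $H=D_\alpha^\circ\sigma_b$.* Since $D_\alpha^\circ$ is traceless, the other two colours drop out of the trace:
$$\langle\operatorname{Tr}H\rangle=k\kappa_nT_n+kg\big\langle\operatorname{Tr}(D_\alpha^\circ D_\alpha^2)\big\rangle=k\kappa_nT_n+O(d_b/n).$$
The operator $H$ is a sum of boundedly many monomials with coefficients $O(p_b)$. The two rules therefore give $\langle\partial H\rangle=O(p_bG_bd_b)=O(d_b/n)$. Finally,
$$G_b\big|\big\langle(\xi,D_\alpha^\circ\sigma_b^2\xi)\big\rangle\big|\le G_b\big\langle|D_\alpha|\,\|\xi_{b\alpha}\|\,\|\sigma_b\|^2\,|\xi|\big\rangle\le K\sqrt{kd_b}=K\frac{d_b}{\sqrt n}.$$
The expectation in (6.3) thus equals $k\kappa_nT_n+O(d_b/\sqrt n)$. Since $n^{-1}\sum_{b\ni\alpha}G_b^2d_b=B_n\le K$, we obtain
$$\Big(1+\frac{\kappa_nB_n}{n}\Big)T_n=B_n+O(n^{-1/2}).\tag{6.4}$$

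Equations (6.2) and (6.4) pass to the limit $N\to\infty$ by Section 4. Proposition 1.3 then gives $A_b\Gamma_b\to1/Z$ and $T_n^{\rm Wick}/B_n\to1$. It also gives
$$\frac{\kappa_nB_n}n\longrightarrow-\frac{2g\gamma^2}{3Z}=-\frac{2(Z-1)}{3Z}.$$
Inserting this in (6.4) proves (1.9), and completes the proof of Theorem 1.4. ∎

## Conclusion

The non-branching sector of the renormalizable $SU(2)$ group field theory exists at small couplings, and remains interacting at arbitrarily large spins. Asymptotic freedom played no role in the construction. It was enough that the coupling is small at every scale.

Three questions are left open. We have not proved Borel summability, since the convexity argument requires real couplings. We do not know how far the family extends as $g$ grows. The branching sextic vertex is not covered, because it is not a function of the spectra of the matrices $X_\alpha$ alone.

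## Appendices

### A.1. Proof of Proposition 1.2

Let $\|s\|_*\le\frac12$. Extend the sequences $n^2-1$ and $s_n$ to even, piecewise affine functions on $\mathbb R$ which vanish on $[-1,1]$. Their derivatives at $t$ are bounded by $3|t|$. Formula (1.3) then defines $G(n,p,q)$ for real $n\ge1$ and real $p,q$. We include $N=\infty$ by replacing $\chi$ with $1$.

Let $\omega=n^2+p^2+q^2$, which is comparable to $A$. View $G$ as a function of $A$ and of $\Sigma=s_n+s_p+s_q$, with $|\Sigma|\le A/2$. Its derivatives of order $i\le3$ are $O(A^{-1-i})$, uniformly in $N$. Therefore $f_n(p,q)=pq\,G(n,p,q)$ satisfies, almost everywhere,
$$|\partial_nf|\le Kn/\omega,\qquad|\partial_p\partial_qf|\le K/\omega .\tag{A.1}$$

*A convergent formula for $y_n$.* Let $I_n=\{1-n,3-n,\dots,n-1\}$. The function $f_n$ is symmetric, and odd in each variable. For an integer $p\ge1$, the sum $\sum_{\ell\in I_n}f_n(p,p+\ell)$ equals the sum of $f_n(p,q)$ over the blocks $(n,p,q)$, because the extra terms cancel by oddness. This is the Racah–Speiser rule. For finite $N$ it gives $y=\mathcal Y_N(s)$, where
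$$\mathcal Y_N(s)_n=\frac1{2n}\sum_{\ell\in I_n}\Phi_n(\ell),\tag{A.2}$$
$$\Phi_n(\ell)=\sum_{p\in\mathbb Z}\Big[f_n(p,p+\ell)-\tfrac12f_1(p,p)-\tfrac12f_1(p+\ell,p+\ell)\Big].$$
With $q=p+\ell$, the bracket equals
$$\int_1^n\partial_tf_t(p,q)\,dt-\frac12\int_p^q\!\!\int_p^q\partial_{p'}\partial_{q'}f_1(p',q')\,dp'dq'.$$
At fixed $n$ and $\ell$, it is $O(p^{-2})$ by (A.1), uniformly in $N$ and $s$. So (A.2) also makes sense for $N=\infty$. By dominated convergence, $\mathcal Y_N(s^N)\to\mathcal Y_\infty(s)$ pointwise whenever $s^N\to s$ pointwise in the ball $\|s\|_*\le\frac12$.

*Bounded increments.* For finite $N$, the second difference of $\Phi_n$ at $\ell$ is minus the sum over $p$ of the integrals of $\partial_p\partial_qf_n$ over the squares $[p,p+1]\times[p+\ell,p+\ell+1]$. Thus (A.1) gives
$$|\Phi_{n+1}(\ell)-\Phi_n(\ell)|\le K,\qquad|\Phi_n(\ell+1)-2\Phi_n(\ell)+\Phi_n(\ell-1)|\le K/n .\tag{A.3}$$
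These bounds pass to $N=\infty$. Since $\Phi_n$ is even, the second one implies $|\Phi_n(\ell\pm1)-\Phi_n(\ell)|\le K$ for $|\ell|\le n$.

If $u$ is uniform on $[0,1)$, then $2\lfloor nu\rfloor-n+1$ is uniform on $I_n$. It changes by $\pm1$ when $n$ is replaced by $n+1$. Comparing the averages in (A.2) through this coupling, we find
$$\|\mathcal Y_N(s)\|_{\rm Lip}\le K_0,\qquad\text{where }\|y\|_{\rm Lip}=\sup_n|y_{n+1}-y_n| .\tag{A.4}$$

*Contraction.* Each $\mathcal Y_N(s)_n$ is holomorphic in $s$. Cauchy's estimate and (A.4) give
$$\|\mathcal Y_N(s)-\mathcal Y_N(s')\|_{\rm Lip}\le4K_0\|s-s'\|_*\qquad\text{for }\|s\|_*,\|s'\|_*\le\tfrac14 .\tag{A.5}$$
For sequences $y,y'$ which vanish at $n=1$ and have Lipschitz norm at most $K_0$, the discrete Leibniz rule gives
$$\|V'(y)-V'(y')\|_*\le K(|g|+|\lambda|)\,\|y-y'\|_{\rm Lip}.\tag{A.6}$$
For small couplings, $s\mapsto V'(\mathcal Y_N(s))$ is therefore a contraction of the ball $\|s\|_*\le\frac14$, uniformly in $N\le\infty$. This gives existence, uniqueness, holomorphy, reality and (1.5).

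The ball is compact for pointwise convergence. Any limit point of the solutions as $N\to\infty$ solves the equation for $N=\infty$. That equation has a unique solution and does not involve $\chi$, which proves the last assertion. ∎

### A.2. Proof of Proposition 1.3

Write $\mathcal Y=\mathcal Y_\infty$. Let $[\,\cdot\,]_*$ and $[\,\cdot\,]_{\rm Lip}$ be the seminorms obtained by replacing $\sup_n$ with $\limsup_n$ in the two norms. Inequality (A.6) holds for these seminorms, with the same proof.

Inequality (A.5) holds for them too. Given $s$ and $s'$, let $s''$ have the increments of $s$ for $n<n_0$, and those of $s'$ afterwards. It lies in the same ball, and $\|s-s''\|_*\to[s-s']_*$ as $n_0\to\infty$. The sequence $s''-s'$ is eventually constant. So for $n\ge n_0$, the difference of the two corresponding functions $f$ satisfies (A.1) with an extra factor $K_{n_0}\omega^{-1/2}\le K_{n_0}/n$. The proof of (A.4) then gives $[\mathcal Y(s'')-\mathcal Y(s')]_{\rm Lip}=0$. Applying (A.5) to $s$ and $s''$ proves the claim.

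Now take the trial sequences
$$s_n^\star=(Z-1)(n^2-1),\qquad y_n^\star=-\gamma(n-1).$$
Since $g\gamma^2=Z-1$, we have $[V'(y^\star)-s^\star]_*=0$. We next compute $\mathcal Y(s^\star)$. For $n\ge2$, put
$$\tilde n^2=n^2-3+m^2/Z,\qquad u=p+\ell/2,\qquad\mu^2=\tilde n^2/2+\ell^2/4 .$$
Then
$$f_n(p,p+\ell)-\frac1{2Z}=-\frac{\tilde n^2+\ell^2}{4Z(u^2+\mu^2)}.$$
Poisson summation gives $\sum_p(u^2+\mu^2)^{-1}=\frac\pi\mu\big(1+O(e^{-2\pi\mu})\big)$. The series $\sum_p\big(f_1(p,p)-\frac1{2Z}\big)$ converges absolutely. Hence, uniformly for $|\ell|\le n$,
$$\Phi_n(\ell)=\text{const}-\frac{\pi(n^2+\ell^2)}{2Z\sqrt{2n^2+\ell^2}}+O(1/n).$$
The average over $I_n$ is the midpoint rule for $t=\ell/n\in[-1,1]$, with relative error $O(n^{-2})$. Since
$$\int_0^1\frac{1+t^2}{\sqrt{2+t^2}}\,dt=\frac{\sqrt3}2,$$
we obtain $\mathcal Y(s^\star)_n=-\gamma n+\text{const}+O(1/n)$. Thus $[\mathcal Y(s^\star)-y^\star]_{\rm Lip}=0$.

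For the solution of (1.4), it follows that
$$[y-y^\star]_{\rm Lip}\le4K_0[s-s^\star]_*\le K(g+\lambda)\,[y-y^\star]_{\rm Lip}.$$
Both seminorms therefore vanish at small couplings. This gives $y_n/n\to-\gamma$ and $s_n/n^2\to Z-1$, hence $A_bG_b\to1/Z$.

Finally, $B_n$ is a Riemann sum over half of the lattice points of the region $|p-q|<n<p+q$. By Lemma 1.1, its part with $p_b\ge Ln$ is $O(1/L)$. Therefore
$$B_n\longrightarrow\frac1{2Z^2}\iint_{|p-q|<1<p+q}\frac{pq\,dp\,dq}{(1+p^2+q^2)^2}=\frac1{4\pi Z^2}\int_{\mathbb R^3}\frac{d^3z}{(2|z|^2+3/2)^2}=\frac{\pi}{8\sqrt3\,Z^2}=\frac\gamma{3Z}.$$
In the first equality, $p$ and $q$ are the distances from $z$ to the points $(\pm\frac12,0,0)$, so that $d^3z=2\pi pq\,dp\,dq$. ∎
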